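\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\THH}{\mathit{THH}}
\newcommand{\Ddim}{\mathrm{Ddim}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\title[Few singular fibres]{Frobenius maps and Lefschetz fibrations with few singular fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper uses reduction modulo large primes to find closed Reeb orbits. The argument takes place in Hochschild homology, and its link with dynamics comes from Lefschetz fibrations.

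In \cite{seidel}, Seidel proposed to describe the wrapped Fukaya category of the total space of such a fibration as a localization of a directed algebra, and its symplectic homology as a Hochschild homology group. Both descriptions have since been established \cite{bee,gps,ganatra}. They do not say whether the resulting groups contain anything besides constant loops. If a contact form on the boundary has no closed Reeb orbit, then nothing else is there. Excluding this algebraically is Viterbo's approach to the Weinstein conjecture \cite{viterbo}; see \cite{ganatra2} for a discussion of the problem. We solve it when the number of singular fibres does not exceed the complex dimension.

\begin{theorem*}
Let $X^{2n}$ be a Weinstein manifold with trivialized canonical bundle. Suppose that $X$ has a Lefschetz fibration with Weinstein fibre and at most $n$ singular fibres. Then every contact form on the boundary of $X$ has a closed Reeb orbit of positive mean index.
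\end{theorem*}

Each singular fibre may contain any number of nodes. Nothing further is assumed about the smooth fibre or the vanishing cycles, and the contact form may be degenerate. The statement becomes false if $n+1$ singular fibres are allowed.

What we really use is that the diagonal dimension of the wrapped Fukaya category is less than $n$ (Theorem \ref{th:reeb}). The algebraic result behind this concerns any smooth dg algebra over $\Z[1/N]$ which is rationally Calabi--Yau of dimension $n$. If its rational diagonal dimension is less than $n$, then for almost all primes $p$, its reduction mod $p$ either vanishes or has Hochschild homology in a degree which grows at least linearly with $p$ (Corollary \ref{th:dimension}). Read backwards, this bounds dimensions from below. For instance, if a smooth affine variety of dimension $n$ has a volume form with at most logarithmic poles, then every Weinstein Lefschetz fibration on it has at least $n+1$ singular fibres (Theorem \ref{th:lower}).

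The proof compares two properties of the cyclotomic Frobenius. It never annihilates a Calabi--Yau class, because such a class can be mapped to the generator of a free bimodule. It also multiplies internal degrees by $p$, and small diagonal dimension forces the Calabi--Yau class to have positive internal degree.

The Weinstein conjecture is known in dimension three \cite{taubes}. In higher dimensions, earlier results on open books put conditions on the page or the binding \cite{dgz,am}. Results based on vanishing of symplectic cohomology \cite{viterbo}, or on dilations \cite{ss}, need that structure to be established first. The relation between Lefschetz fibrations and categorical dimensions is due to Bai and C\^ot\'e \cite{bc}. Their lower bounds, which concern the Rouquier dimension, come from commutative algebra and mirror symmetry. On the algebraic side, our model is Kaledin's noncommutative version of the Deligne--Illusie method \cite{kaledin}, in the form given to it by Mathew \cite{mathew}. That method needs properness, which fails for every nonzero wrapped Fukaya category considered here \cite{ganatra2}. The behaviour of the Frobenius on filtered rings is well known \cite[Appendix A]{ammn}; we derive the version needed for unbounded filtrations.

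We do not prove the Weinstein conjecture for all Weinstein fillable manifolds. The end of the paper explains where the argument stops.

\section{The height of a Hochschild class}

We begin with some characteristic zero algebra. We attach a number to each Hochschild homology class, estimate it by the diagonal dimension, and interpret it by means of a Rees algebra.

\subsection*{Notation}
Let $\Lambda = \Z[1/N]$ for some $N \geq 1$. Algebras over $\Lambda$ are unital dg algebras, graded homologically, and possibly unbounded in both directions. Algebras and bimodules are taken to be torsion-free, which can be achieved up to quasi-isomorphism. We write $B_\Q = B \otimes \Q$, and $B_p = B \otimes \F_p$ for primes $p \nmid N$. ``Almost all'' means all but finitely many.

For a bimodule $M$, the Hochschild complex is
\[
CC(B;M) = \bigoplus_{k \geq 0} M \otimes B^{\otimes k}[k],
\]
and $k$ is called the length. We omit $M$ if it is the diagonal bimodule. The algebra is \emph{smooth} if its diagonal bimodule is perfect. In that case, $x \in HH_n(B_\Q)$ is a \emph{Calabi--Yau class} if cap product with it is an isomorphism
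\begin{equation} \label{eq:cy}
HH^*(B_\Q;M) \longrightarrow HH_{n-*}(B_\Q;M)
\end{equation}
for every $B_\Q$-bimodule $M$. No lift to negative cyclic homology is required.

\subsection*{Truncations}
Let $\tau_{\geq s}B \subset B$ be the subcomplex spanned by all elements of degree $>s$ and the cycles of degree $s$. These subcomplexes form a multiplicative filtration. Hence we get subcomplexes $F^s \subset CC(B_\Q)$, given in length $k$ by
\[
F^s(B_\Q^{\otimes k+1}) = \sum_{s_0 + \cdots + s_k = s} \tau_{\geq s_0}B_\Q \otimes \cdots \otimes \tau_{\geq s_k}B_\Q.
\]
A class in $HH_*(B_\Q)$ has \emph{height $\geq s$} if it is represented by a cycle in $F^s$.

By choosing complements to the cycles in each degree, one gets a splitting into subcomplexes
\begin{equation} \label{eq:split}
B_\Q = \bigoplus_i B^{(i)}, \qquad \tau_{\geq s}B_\Q = \bigoplus_{i \geq s} B^{(i)},
\end{equation}
where $B^{(i)}$ has homology only in degree $i$. The splitting need not respect the product.

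\begin{example}
Let $Q$ be a closed oriented connected $n$-manifold, and $B$ the algebra of chains on its based loop space. Then $CC(B_\Q)/F^1$ computes the Hochschild homology of $\Q[\pi_1(Q)]$. The class of constant loops has height $\geq 1$ exactly when $[Q]$ maps to zero in $H_n(\pi_1(Q);\Q)$. Positive height is therefore an algebraic version of rational inessentiality.
\end{example}

\begin{lemma} \label{th:length}
If $x \in HH_n(B_\Q)$ is represented by a cycle of length $\leq d$, then it has height $\geq n-d$.
\end{lemma}

\begin{proof}
Set $s = n-d$. By \eqref{eq:split} and the K\"unneth formula, $B_\Q^{\otimes k+1}/F^s$ has homology only in degrees $<s$. Filtering by length, one sees that the length $\leq d$ part of $CC(B_\Q)/F^s$ has homology only in degrees $<s+d = n$. So $x$ maps to zero in the homology of $CC(B_\Q)/F^s$.
\end{proof}

\subsection*{Diagonal dimension}
Let $B$ be smooth. The \emph{diagonal dimension} $\Ddim(B_\Q)$ \cite{bf} is the least $d \geq 0$ with the following property. There are perfect left and right $B_\Q$-modules $G$, $G'$ such that the diagonal bimodule can be built from $G \otimes G'$ in $d+1$ steps. This means that it is a retract of an iterated extension of $d+1$ objects, each of which is a retract of a finite sum of shifts of $G \otimes G'$. The diagonal dimension is Morita invariant.

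\begin{lemma} \label{th:ddim}
Suppose that $\Ddim(B_\Q) \leq d$. After inverting finitely many further primes, and replacing $B$ by a Morita equivalent algebra, every class in $HH_n(B_\Q)$ has height $\geq n-d$.
\end{lemma}

\begin{proof}
The modules $B_\Q$, $G$ and the dual of $G'$ are all retracts of a single finite twisted complex of free modules. That complex is defined over $\Z[1/N']$ for some $N'$, and we may assume that it contains the free module as a summand there. Pass to its endomorphism algebra. This reduces us to the case where the diagonal is built in $d+1$ steps from $B_\Q \otimes B_\Q$.

Let $P_j$ be the length $\leq j$ part of the bar resolution, and $Q_j$ the cone of $P_j \rightarrow B_\Q$. We have bimodule maps
\[
B_\Q = Q_{-1} \longrightarrow Q_0 \longrightarrow \cdots \longrightarrow Q_d.
\]
The standard contraction of the augmented bar complex raises length by one, so each of these $d+1$ maps is zero on homology. By the ghost lemma \cite{rouquier}, their composite vanishes in the derived category of bimodules. Hence $P_d \rightarrow B_\Q$ has a section. It follows that every Hochschild class has a representative of length $\leq d$, and Lemma \ref{th:length} applies.
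\end{proof}

\subsection*{Localizations of directed algebras}
We treat categories with finitely many objects as algebras. Call $A$ \emph{directed with $k$ blocks} if its objects are divided into $k$ ordered groups, subject to the following conditions. Each object has endomorphism algebra $\Lambda$. All morphism complexes are perfect over $\Lambda$. Between distinct objects, morphisms only go from an earlier group to a strictly later one. If these conditions hold on homology, one can make them hold strictly by passing to a quasi-isomorphic subcategory.

Recall that $A \rightarrow B$ is a \emph{homological epimorphism} if the derived tensor product $B \otimes_A B$ maps quasi-isomorphically to $B$. We use the same term for the corresponding functors between categories of perfect modules. Dg quotients are examples \cite{drinfeld}. They include the localizations along natural transformations from \cite{seidel}.

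\begin{lemma} \label{th:directed}
If $A$ is directed with $k \geq 1$ blocks, then it is smooth, and $\Ddim(A_\Q) \leq k-1$. Smoothness, and any upper bound on the diagonal dimension, pass from the source of a homological epimorphism to its target.
\end{lemma}

\begin{proof}
Take the reduced bar resolution of $A$ relative to its objects. It has terms only in lengths $0,\dots,k-1$. Each term is a finite sum of representable bimodules tensored with perfect complexes of $\Lambda$-modules. Over $\Q$, those complexes split into shifted copies of $\Q$. This proves the first part. For the second one, note that $M \mapsto B \otimes_A M \otimes_A B$ takes the diagonal to the diagonal, and preserves exterior products of perfect modules.
\end{proof}

\subsection*{A Rees algebra}
Let $t$ be a central variable of degree zero and weight one, and write $v = t^{-1}$. Consider the algebras
\begin{equation} \label{eq:rees}
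R = \bigoplus_{j \in \Z} (\tau_{\geq \lceil j/2 \rceil}B)\, t^j \;\subset\; B' = B[t,t^{-1}].
\end{equation}
Both are linear over $\Lambda[v]$. The weight $j$ part of $R$ lies in degrees $\geq j/2$. Therefore, for every $p$,
\begin{equation} \label{eq:connective}
\text{the weight $j$ part of $CC(R_p)$ lies in degrees $\geq j/2$.}
\end{equation}
We use half steps in \eqref{eq:rees} because the next construction costs one unit of weight.

\begin{lemma} \label{th:rees}
Let $x \in HH_n(B_\Q)$ have height $\geq s$, and set $w = 2s-1$. Then the exterior product
\[
x' = x \times t^w \frac{dt}{t} \in HH_{n+1}(B'_\Q)
\]
lies in the image of $HH_{n+1}(R_\Q)$.
\end{lemma}

\begin{proof}
By \eqref{eq:split}, we have $R_\Q = \bigoplus_i B^{(i)}t^{2i} \otimes \Q[v]$ as a complex of $\Q[v]$-modules. Hence, the weight $2s$ part of the relative Hochschild complex $CC(R_\Q/\Q[v])$ is $F^s\, t^{2s}$. By assumption, the class $x\, t^{2s} \in HH_n(B'_\Q/\Q[v])$ lifts to $HH_n(R_\Q/\Q[v])$.

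For any $\Q[v]$-algebra $S$, the absolute complex $CC(S)$ is a module over $CC(\Q[v]) \simeq \Omega = \Q[v] \oplus \Q[v]\,dv$. The relative complex is the derived tensor product $CC(S) \otimes_\Omega \Q[v]$. The map of $\Omega$-modules $\Q[v][1] \rightarrow \Omega$, $1 \mapsto dv$, therefore gives a natural map
\[
HH_n(S/\Q[v]) \longrightarrow HH_{n+1}(S).
\]
For $S = B'_\Q$, it sends $x\,t^{2s}$ to $\pm x \times t^{2s}dv = \mp x'$. Now use naturality for $R_\Q \rightarrow B'_\Q$.
\end{proof}

\section{Frobenius maps}

We now list the properties of topological Hochschild homology which enter the argument, and prove a nonvanishing statement for Calabi--Yau classes.

\subsection*{The input from topology}
Let $B$ be a ring spectrum, and $M$ a bimodule. The spectrum $\THH(B;M^{\otimes_B p})$ carries an action of the cyclic group $C_p$, which rotates the factors. There is a Frobenius map to the associated Tate construction,
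\[
\varphi: \THH(B;M) \longrightarrow \THH(B;M^{\otimes_B p})^{tC_p}.
\]
See \cite[Chapter III]{ns} for diagonal coefficients, and \cite{lm,kmn} for general ones. No connectivity assumptions are involved. We need the following facts.

\begin{enumerate}
\item[(T1)] $\varphi$ is natural in the pair $(B,M)$. For $M = B$, it is the cyclotomic Frobenius $\THH(B) \rightarrow \THH(B)^{tC_p}$. If $B$ is the sphere spectrum $\Sph$, it is the Tate diagonal $M \rightarrow (M^{\otimes p})^{tC_p}$.
\item[(T2)] The cyclotomic Frobenius is compatible with exterior products, under the equivalence $\THH(B_1) \otimes \THH(B_2) \simeq \THH(B_1 \otimes B_2)$ \cite[Section IV.2]{ns}.
\item[(T3)] $\THH(\Sph[t,t^{-1}]) = \Sigma^\infty_+ LS^1$ is the sum of its weight $w$ parts, each equivalent to $\Sigma^\infty_+S^1$. On the weight $w$ part, $\varphi$ factors through the Tate construction of the weight $pw$ part \cite[Section IV.3]{ns}.
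\end{enumerate}

An algebra $B$ over $\Lambda$ can be regarded as a ring spectrum. Rationalization commutes with tensor products and colimits, so
\begin{equation} \label{eq:rational}
\pi_*\THH(B;M) \otimes \Q = HH_*(B_\Q;M_\Q).
\end{equation}
Replacing tensor products over $\Sph$ by those over $\Lambda$, and reducing mod $p$, gives an equivariant map from $\THH(B;M^{\otimes_B p})$ to $CC(B_p;M_p^{\otimes_{B_p} p})$. Here all tensor products are derived. Composing it with $\varphi$, we get a natural map
\begin{equation} \label{eq:phi}
\Phi: \pi_*\THH(B;M) \longrightarrow \pi_*\, CC(B_p;M_p^{\otimes_{B_p} p})^{tC_p}.
\end{equation}
For diagonal coefficients, the target is $\pi_*\,CC(B_p)^{tC_p}$, where $C_p$ acts as a subgroup of the circle.

\subsection*{Calabi--Yau classes}
For algebras which are not proper, we have no general injectivity theorem for Frobenius maps at our disposal. The following is a substitute.

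\begin{lemma} \label{th:nonzero}
Let $B$ be smooth over $\Lambda$. Let $\xi \in \pi_n\THH(B)$ be an element whose rationalization is a Calabi--Yau class. Then for almost all $p$, either $B_p$ is acyclic or $\Phi(\xi) \neq 0$.
\end{lemma}

\begin{proof}
Take the shifted free bimodule $M = (B \otimes_\Lambda B)[n]$. Its generator $1 \otimes 1$ defines a map of pairs $(\Sph,\Sph^n) \rightarrow (B,M)$, and hence a class $e \in \pi_n\THH(B;M)$.

By \eqref{eq:cy}, there is a morphism $B_\Q \rightarrow M_\Q$ in the derived category of bimodules which takes the rationalization of $\xi$ to that of $e$. Since the diagonal is perfect, a nonzero multiple of this morphism is defined over $\Lambda$. By \eqref{eq:rational}, a further multiple $f: B \rightarrow M$ satisfies
\[
f_*\xi = c\,e \in \pi_n\THH(B;M)
\]
for some integer $c \neq 0$. Note that $c$ does not depend on $p$. Naturality of \eqref{eq:phi} gives $(f^{\otimes p})_*\Phi(\xi) = c\,\Phi(e)$. So it suffices to show that $\Phi(e) \neq 0$ whenever $B_p$ is not acyclic.

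Because $M$ is free, there is an equivariant equivalence
\[
CC(B_p;M_p^{\otimes_{B_p} p}) \simeq (B_p[n])^{\otimes p},
\]
with the permutation action on the right. If $B_p$ is not acyclic, its unit is nonzero in homology, so there is a chain map $\lambda: B_p \rightarrow \F_p$ with $\lambda(1) = 1$. By (T1), $\lambda^{\otimes p}$ takes $\Phi(e)$ to the class of the Tate diagonal
\[
Z \longrightarrow (\F_p \otimes Z^{\otimes p})^{tC_p}
\]
for $Z = \Sph^n$. Both sides are exact functors of the spectrum $Z$ \cite[Section III.1]{ns}, so this natural transformation commutes with suspension. For $Z = \Sph$, it is the unit of $\F_p^{tC_p}$, which is nonzero. Hence it is nonzero for $Z = \Sph^n$ as well.
\end{proof}

\section{Hochschild homology}

Here the two preceding sections are combined. The Frobenius image of a Calabi--Yau class of positive height is nonzero, and yet comes from a highly connected complex. This forces Hochschild homology to extend to high degrees.

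\subsection*{The main estimate}

\begin{theorem} \label{th:main}
Let $B$ be smooth over $\Lambda$, and suppose that $B_\Q$ has a Calabi--Yau class of height $\geq s$, where $s \geq 1$. Then for almost all $p$, either $B_p$ is acyclic, or
\[
HH_m(B_p) \neq 0 \quad \text{for some } m \geq p(s-\tfrac12)-1.
\]
\end{theorem}

\begin{proof}
Let $x \in HH_n(B_\Q)$ be the given class. Take $R \subset B'$ as in \eqref{eq:rees}, and $w = 2s-1$. The algebra $B'$ is smooth. The class $x'$ from Lemma \ref{th:rees} is a product of Calabi--Yau classes, hence is itself one.

By \eqref{eq:rational}, there is a $\xi \in \pi_n\THH(B)$ whose rationalization is a nonzero multiple of $x$. Let $\eta \in \pi_1\THH(\Sph[t,t^{-1}])$ be a class of weight $w$ whose rationalization is $t^w dt/t$. By Lemma \ref{th:rees}, the product
\[
\xi' = \xi \times \eta \in \pi_{n+1}\THH(B')
\]
comes from $\THH(R)$ rationally. After replacing $\xi$ by a nonzero multiple, we may assume that $\xi'$ is the image of some $\zeta \in \pi_{n+1}\THH(R)$. All these choices are independent of $p$.

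Apply Lemma \ref{th:nonzero} to $B'$ and $\xi'$. Take a prime $p$ outside the resulting finite set, such that $B_p$ is not acyclic. Then $\Phi(\xi') \neq 0$.

The complex $CC(B'_p)$ splits equivariantly by weight. By (T2) and (T3), $\Phi(\xi')$ comes from the Tate construction of the summand $CC(B'_p)_{pw}$. Therefore it remains nonzero under projection to that summand. On the other hand, $\Phi(\xi')$ is the image of $\Phi(\zeta)$, and the map $CC(R_p) \rightarrow CC(B'_p)$ preserves weights. It follows that
\begin{equation} \label{eq:key}
CC(R_p)_{pw} \longrightarrow CC(B'_p)_{pw}
\end{equation}
induces a nonzero map on Tate constructions. In particular, \eqref{eq:key} is nonzero in the derived category of $\F_p[C_p]$-modules.

By \eqref{eq:connective}, the source of \eqref{eq:key} lies in degrees $\geq pw/2$. If the target had homology only in degrees $<pw/2$, the map would vanish, by the standard $t$-structure. So the target has homology in some degree $\geq pw/2$. By the K\"unneth formula, that homology is $HH_*(B_p) \oplus HH_{*-1}(B_p)$.
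\end{proof}

\subsection*{The dimension bound}
Smoothness, Calabi--Yau classes and Hochschild homology are Morita invariant, as is acyclicity. Together with Lemma \ref{th:ddim}, Theorem \ref{th:main} therefore gives:

\begin{corollary} \label{th:dimension}
Let $B$ be smooth over $\Lambda$. Suppose that $B_\Q$ has a Calabi--Yau class of degree $n$, and that $d = \Ddim(B_\Q) < n$. Then for almost all $p$, either $B_p$ is acyclic, or $HH_m(B_p) \neq 0$ for some $m \geq p(n-d-\frac12)-1$. \qed
\end{corollary}

\begin{corollary} \label{th:fg}
In the situation of Corollary \ref{th:dimension}, either $B_\Q$ is acyclic, or $HH_*(B)$ is not finitely generated as a $\Lambda$-module.
\end{corollary}

\begin{proof}
If $B_\Q$ is not acyclic, its Calabi--Yau class is nonzero. If moreover $HH_*(B)$ were finitely generated, the groups $HH_*(B_p)$ would all be nonzero, and would lie in a range of degrees independent of $p$.
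\end{proof}

\section{Symplectic geometry}

We finally translate these results into statements about Reeb orbits and Lefschetz fibrations. Throughout, $X$ is a finite type Weinstein manifold of dimension $2n>0$, with a trivialization of its canonical bundle. All gradings and indices refer to that trivialization.

\subsection*{The wrapped Fukaya category}
We use the following results.

\begin{enumerate}
\item[(W1)] The wrapped Fukaya category $\W(X)$ is defined over $\Z$, compatibly with change of coefficients. It is generated by the finitely many cocores \cite{cdgg,gps}.
\item[(W2)] Over any field $\K$, there is an isomorphism $HH_m(\W(X;\K)) \cong SH^{n-m}(X;\K)$, and $\W(X;\K)$ has a Calabi--Yau class of degree $n$. This is proved in \cite{ganatra} for nondegenerate Liouville manifolds. Weinstein manifolds are nondegenerate by \cite{cdgg,gps,gao}.
\item[(W3)] Given a Lefschetz fibration on $X$ with Weinstein fibre, the thimbles form a full exceptional collection in the category stopped at the fibre. Their morphism complexes are perfect over $\Z$, and $\W(X)$ is a quotient of that category \cite{gps}. After deformation, such a fibration always exists \cite{gp}.
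\item[(W4)] For a Weinstein subdomain $X_0 \subset X$, restriction $\W(X) \rightarrow \W(X_0)$ is a quotient functor, up to direct summands \cite{gps}.
\end{enumerate}

By (W1), (W3) and Lemma \ref{th:directed}, $\W(X)$ is Morita equivalent to a smooth algebra over $\Z$. Write $d(X)$ for its rational diagonal dimension. Then Corollary \ref{th:dimension} and (W2) give:

\begin{theorem} \label{th:sh}
Suppose that $d(X)<n$. Then for almost all $p$, either $SH^*(X;\F_p) = 0$, or
\[
SH^k(X;\F_p) \neq 0 \quad \text{for some } k \leq n+1-p\,(n-d(X)-\tfrac12). \qed
\]
\end{theorem}

As in Corollary \ref{th:fg}, it follows that if $d(X)<n$ and $SH^*(X;\Q) \neq 0$, then $SH^*(X;\Z)$ is not a finitely generated abelian group.

\subsection*{Singular fibres}
From now on, Lefschetz fibrations have Weinstein fibres, and several critical points may share a critical value. In terms of vanishing cycles, having $k$ singular fibres means that the ordered collection of cycles is divided into $k$ consecutive groups, each consisting of pairwise disjoint spheres.

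\begin{lemma} \label{th:lefschetz}
Suppose that $X$ has a Lefschetz fibration with at most $k$ singular fibres, where $k \geq 1$. Then $d(X) \leq k-1$. The same bound holds for every Weinstein subdomain of $X$.
\end{lemma}

\begin{proof}
Perturb the fibration so that the critical values become distinct. The thimbles belonging to one of the original singular fibres have disjoint vanishing cycles. By choosing the perturbation differently, they can be put in any order without changing their isotopy classes. Hence they are mutually orthogonal, and the exceptional collection in (W3) is directed with at most $k$ blocks. Now apply Lemma \ref{th:directed} and (W4).
\end{proof}

\subsection*{Closed orbits}
Write $\Delta(\gamma)$ for the mean Conley--Zehnder index of a periodic orbit $\gamma$. Our sign convention is that $\Delta>0$ for the Reeb orbits on an ellipsoid in $\C^n$.

\begin{lemma} \label{th:index}
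Suppose that the boundary of $X$ has a contact form all of whose closed Reeb orbits, if there are any, satisfy $\Delta \leq 0$. Then over every field, $SH^*(X)$ is nonzero and vanishes in negative degrees.
\end{lemma}

\begin{proof}
Compute $SH^*(X)$ as the direct limit of the Floer cohomologies of Hamiltonians which are radial for this contact form, and linear at infinity with slopes that are not periods. Fix one such Hamiltonian. Its $1$-periodic orbits form a compact set. Each is either constant or corresponds to a closed Reeb orbit with the same mean index.

The mean index is continuous. So after a sufficiently small nondegenerate perturbation, all $1$-periodic orbits satisfy $\Delta<1$. The Conley--Zehnder index $\mu$ is an integer with $|\mu-\Delta| \leq n$ \cite{sz}, hence $\mu \leq n$. The degree of a generator is $n-\mu$, so the Floer complex vanishes in negative degrees.

The unit is represented by a nonzero cocycle of degree zero, namely the sum of the interior minima. It is not a coboundary, since there is nothing in degree $-1$. Continuation maps preserve the unit, so it remains nonzero in the limit.
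\end{proof}

\begin{theorem} \label{th:reeb}
If $d(X)<n$, then every contact form on the boundary of $X$ has a closed Reeb orbit with $\Delta>0$. This applies if $X$ has a Lefschetz fibration with at most $n$ singular fibres, and also to all Weinstein subdomains of such an $X$.
\end{theorem}

\begin{proof}
Otherwise, Lemma \ref{th:index} shows that $SH^*(X;\F_p)$ is nonzero and concentrated in degrees $\geq 0$, for every $p$. For large $p$, that contradicts Theorem \ref{th:sh}. The second sentence follows from Lemma \ref{th:lefschetz}.
\end{proof}

One can state this without mentioning a filling. By a \emph{positive multitwist} we mean a product of right-handed Dehn twists along pairwise disjoint framed Lagrangian spheres.

\begin{corollary}
Let $n \geq 3$, and let $P^{2n-2}$ be any Weinstein domain with $c_1(P) = 0$. The Weinstein conjecture holds for every contact open book with page $P$ whose monodromy is a product of at most $n$ positive multitwists.
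\end{corollary}

\begin{proof}
The open book bounds the total space $X$ of the corresponding Lefschetz fibration. Since $X$ is obtained from $P \times D^2$ by attaching $n$-handles, $H^2(X;\Z) \rightarrow H^2(P;\Z)$ is injective. Hence $c_1(X) = 0$, and Theorem \ref{th:reeb} applies.
\end{proof}

\subsection*{Lower bounds}
The same argument can be run in the other direction.

\begin{theorem} \label{th:lower}
Suppose that $X$ is one of the following:
\begin{enumerate}
\item[(i)] a Weinstein manifold whose boundary has a contact form as in Lemma \ref{th:index};
\item[(ii)] a smooth affine variety, graded by a nowhere vanishing algebraic volume form which has at most simple poles on a normal crossings compactification;
\item[(iii)] the cotangent bundle of a closed aspherical spin manifold.
\end{enumerate}
Then $d(X) \geq n$. In particular, every Lefschetz fibration on $X$ has at least $n+1$ singular fibres.
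\end{theorem}

\begin{proof}
By Theorem \ref{th:sh} and Lemma \ref{th:lefschetz}, it is enough to show that for all $p$, $SH^*(X;\F_p)$ is nonzero and vanishes in negative degrees. In case (i), that is Lemma \ref{th:index}.

In case (ii), the condition on poles is independent of the compactification. We may therefore assume that the boundary $D = \bigcup_i D_i$ supports an ample divisor. Let $a_i \leq 1$ be the pole order along $D_i$. By \cite{ganatra-pomerleano}, there is a spectral sequence converging to $SH^*(X;\F_p)$ whose first page is a sum indexed by vectors $(v_i)$ of nonnegative integers. Each summand is the cohomology of a torus bundle over a stratum, with degrees raised by $2\sum_i (1-a_i)v_i \geq 0$. The zero vector contributes $H^*(X;\F_p)$. There is nothing in negative degrees, and consequently the unit is not killed.

In case (iii), write $X = T^*Q$. Then $SH^k(X;\F_p) \cong H_{n-k}(LQ;\F_p)$ \cite{abouzaid}. Each component of the free loop space is homotopy equivalent to a covering space of $Q$, hence has no homology in degrees $>n$.
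\end{proof}

Case (ii) includes the complements of smooth ample divisors in projective Calabi--Yau manifolds, for which $SH^0$ is only one-dimensional. It also includes all affine log Calabi--Yau varieties, and the Milnor fibres $\{z_0^e + \cdots + z_n^e = 1\}$ with $e \geq n+1$.

\subsection*{The borderline case}
Consider the mirror of projective space,
\[
(\C^*)^n \longrightarrow \C, \qquad (z_1,\dots,z_n) \longmapsto z_1 + \cdots + z_n + (z_1 \cdots z_n)^{-1},
\]
which for $n = 2$ is the example worked out in \cite{seidel}. It has $n+1$ singular fibres, and its total space is $T^*T^n$. For a flat metric, every closed geodesic has mean index zero. So the numbers of singular fibres in Theorems \ref{th:reeb} and \ref{th:lower} are optimal.

This example also indicates why the existence of closed orbits, with no condition on the index, is a different problem once $d(X) \geq n$. Take $n = 2$, and twist the coefficients by an element $q$ of infinite order in a field. The group algebra of $\Z^2$ then becomes the quantum torus, with relation $z_1z_2 = q\,z_2z_1$. That algebra is smooth and Calabi--Yau, and its Hochschild homology is just the homology of $T^2$. Such elements $q$ exist in fields of every characteristic. An algebraic proof of the remaining cases would therefore have to distinguish untwisted coefficients from twisted ones.

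\begin{thebibliography}{99}

\bibitem{abouzaid}
M.~Abouzaid.
\newblock Symplectic cohomology and Viterbo's theorem.
\newblock In: {\em Free loop spaces in geometry and topology}, European Math. Soc., 2015.

\bibitem{am}
B.~Acu and A.~Moreno.
\newblock Planarity in higher-dimensional contact manifolds.
\newblock {\em Int. Math. Res. Not.}, 2022.

\bibitem{ammn}
B.~Antieau, A.~Mathew, M.~Morrow, and T.~Nikolaus.
\newblock On the Beilinson fiber square.
\newblock {\em Duke Math. J.}, 171, 2022.

\bibitem{bc}
S.~Bai and L.~C\^ot\'e.
\newblock On the Rouquier dimension of wrapped Fukaya categories and a conjecture of Orlov.
\newblock {\em Compos. Math.}, 159, 2023.

\bibitem{bf}
M.~Ballard and D.~Favero.
\newblock Hochschild dimensions of tilting objects.
\newblock {\em Int. Math. Res. Not.}, 2012.

\bibitem{bee}
F.~Bourgeois, T.~Ekholm, and Y.~Eliashberg.
\newblock Effect of Legendrian surgery (with an appendix by S.~Ganatra and M.~Maydanskiy).
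\newblock {\em Geom. Topol.}, 16, 2012.

\bibitem{cdgg}
B.~Chantraine, G.~Dimitroglou Rizell, P.~Ghiggini, and R.~Golovko.
\newblock Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 57, 2024.

\bibitem{dgz}
M.~D\"orner, H.~Geiges, and K.~Zehmisch.
\newblock Open books and the Weinstein conjecture.
\newblock {\em Q. J. Math.}, 65, 2014.

\bibitem{drinfeld}
V.~Drinfeld.
\newblock DG quotients of DG categories.
\newblock {\em J. Algebra}, 272, 2004.

\bibitem{ganatra}
S.~Ganatra.
\newblock Symplectic cohomology and duality for the wrapped Fukaya category.
\newblock Thesis, MIT, 2012; arXiv:1304.7312.

\bibitem{ganatra2}
S.~Ganatra.
\newblock Categorical non-properness in wrapped Floer theory.
\newblock arXiv:2104.06516.

\bibitem{gps}
S.~Ganatra, J.~Pardon, and V.~Shende.
\newblock Sectorial descent for wrapped Fukaya categories.
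\newblock {\em J. Amer. Math. Soc.}, 37, 2024.

\bibitem{ganatra-pomerleano}
S.~Ganatra and D.~Pomerleano.
\newblock Symplectic cohomology rings of affine varieties in the topological limit.
\newblock {\em Geom. Funct. Anal.}, 30, 2020.

\bibitem{gao}
Y.~Gao.
\newblock Functors of wrapped Fukaya categories from Lagrangian correspondences.
\newblock arXiv:1712.00225.

\bibitem{gp}
E.~Giroux and J.~Pardon.
\newblock Existence of Lefschetz fibrations on Stein and Weinstein domains.
\newblock {\em Geom. Topol.}, 21, 2017.

\bibitem{kaledin}
D.~Kaledin.
\newblock Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie.
\newblock {\em Pure Appl. Math. Q.}, 4, 2008.

\bibitem{kmn}
A.~Krause, J.~McCandless, and T.~Nikolaus.
\newblock Polygonic spectra and TR with coefficients.
\newblock arXiv:2302.07686.

\bibitem{lm}
A.~Lindenstrauss and R.~McCarthy.
\newblock On the Taylor tower of relative $K$-theory.
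\newblock {\em Geom. Topol.}, 16, 2012.

\bibitem{mathew}
A.~Mathew.
\newblock Kaledin's degeneration theorem and topological Hochschild homology.
\newblock {\em Geom. Topol.}, 24, 2020.

\bibitem{ns}
T.~Nikolaus and P.~Scholze.
\newblock On topological cyclic homology.
\newblock {\em Acta Math.}, 221, 2018.

\bibitem{rouquier}
R.~Rouquier.
\newblock Dimensions of triangulated categories.
\newblock {\em J. K-Theory}, 1, 2008.

\bibitem{sz}
D.~Salamon and E.~Zehnder.
\newblock Morse theory for periodic solutions of Hamiltonian systems and the Maslov index.
\newblock {\em Comm. Pure Appl. Math.}, 45, 1992.

\bibitem{seidel}
P.~Seidel.
\newblock $A_\infty$-subalgebras and natural transformations.
\newblock {\em Homology Homotopy Appl.}, 10, 2008.

\bibitem{ss}
P.~Seidel and J.~Solomon.
\newblock Symplectic cohomology and $q$-intersection numbers.
\newblock {\em Geom. Funct. Anal.}, 22, 2012.

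\bibitem{taubes}
C.~H. Taubes.
\newblock The Seiberg--Witten equations and the Weinstein conjecture.
\newblock {\em Geom. Topol.}, 11, 2007.

\bibitem{viterbo}
C.~Viterbo.
\newblock Functors and computations in Floer homology with applications, I.
\newblock {\em Geom. Funct. Anal.}, 9, 1999.

\end{thebibliography}
\end{document}
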